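\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\mZ}{\mathbb Z}
\newcommand{\mD}{\mathbb D}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[Thm]{Definition}

\begin{document}

\title[Hyperbolic groups with no manifold models]
{Hyperbolic groups with 3-sphere boundary and no manifold models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a torsion-free hyperbolic group $G$ whose boundary at infinity is $S^3$, but which is not the fundamental group of any closed aspherical topological manifold. This answers a question of Gromov in the negative. The group is cubulated, and has a subgroup of index two which is the fundamental group of a closed smooth aspherical 4-manifold. The obstruction is a free subgroup whose limit set is a wild Cantor set in $\partial^\infty G$. The complement of this Cantor set covers a 3-manifold which bounds no 4-manifold having the required homotopy type of a graph. That such a 3-manifold exists is deduced from OpenAI's recent counterexample to 4-dimensional topological surgery.
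\end{abstract}

\maketitle

\section{Introduction}

The fundamental group of a closed negatively curved $n$-manifold is torsion-free and hyperbolic, and its boundary at infinity is $S^{n-1}$. Gromov \cite[p.~192]{Gr} asked for a topological converse. Let us call a closed aspherical topological manifold with fundamental group $G$ a {\it manifold model} for $G$. The question is then whether every torsion-free hyperbolic group with boundary $S^{n-1}$ has a manifold model.

For $n=2$ the answer is yes, by the classification of convergence groups of the circle. For $n=3$ the question is equivalent to the torsion-free case of Cannon's conjecture, a proof of which was recently announced in \cite{O5}. For $n\geq 6$ the answer is again yes, by a theorem of Bartels, L\"uck and Weinberger \cite{BLW}. We show that for $n=4$ the answer is no.

\vskip 10pt

\noindent {\bf Main Theorem:} There is a torsion-free hyperbolic group $G$ such that:
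\begin{enumerate}
\item $\partial^\infty G$ is homeomorphic to $S^3$,
\item $G$ acts freely and cocompactly on a CAT(0) cube complex,
\item $G$ is {\bf not} the fundamental group of any closed aspherical topological manifold,
\item a subgroup of index two in $G$ is the fundamental group of a closed smooth aspherical 4-manifold.
\end{enumerate}

\vskip 10pt

The strategy comes from work of Davis, Januszkiewicz and Lafont \cite{DJL}. They place a knot in the nerve of a right-angled Coxeter group, and use geodesic retraction to show that it is still knotted in the 3-sphere at infinity. There it is an invariant of the group, and it rules out Riemannian models of nonpositive curvature. We replace the knot by a wild Cantor set, which turns out to rule out all manifold models.

Here is an outline. In Section 3 we consider closed 3-manifolds $Y$ which have a regular cover $\tilde Y$, with free deck group $F$, that is the complement of a Cantor set in $S^3$. Following Freedman \cite{Fr}, we show that the boundaries of the universal 4-dimensional surgery problems are of this kind. Since surgery fails, one of these $Y$ bounds no aspherical 4-manifold with fundamental group $F$. In Section 4 we triangulate $\tilde Y$ without squares, form the associated infinitely generated Coxeter group $W$, and take for $G$ a torsion-free subgroup of finite index in $W\rtimes F$. The main work is to show that $\partial^\infty G$ is a 3-sphere, and that the Cantor set reappears in it as the limit set $\Lambda_F$ of $F$, with $(\partial^\infty G-\Lambda_F)/F\cong Y$. If $G$ had a manifold model $M$, we could then attach $Y$ at infinity to the cover $\tilde M/F$, and would obtain the 4-manifold that does not exist.

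The failure of surgery (Theorem \ref{fail}) is quoted from a recent preprint. It is our only unpublished input, and it is needed only for property (3). Without it, our argument shows that a positive answer to Gromov's question for $n=4$ implies the 4-dimensional topological surgery conjecture.

\section{Previously known obstructions.}

We review the known ways in which a group can fail to have a manifold model of some kind, and state the two results on surgery that we will use.

\subsection{Example: no smooth model.} For each $k\geq 2$ there is a torsion-free hyperbolic group with boundary $S^{4k-1}$ which has no smooth manifold model \cite[Section 5]{BLW}. These groups do have topological models. We refer to \cite{FLW} for a discussion of Gromov's question and of its stable versions.

\subsection{Example: no Riemannian model.} The groups in \cite{DJL} are fundamental groups of smooth locally CAT(0) 4-manifolds, with boundary $S^3$, but not of nonpositively curved Riemannian manifolds. The obstruction is a subgroup $\mZ^2$ with knotted limit set.

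In the positive direction, Bregman and Incerti-Medici \cite{BI} showed that a cubulated hyperbolic group with boundary $S^3$ {\it virtually} has a manifold model, provided it has enough quasiconvex subgroups whose limit sets are locally flat 2-spheres.

\subsection{Example: Poincar\'e duality groups.} In 2026, OpenAI disproved the disc embedding conjecture \cite{O1,O2}. Combining this with the reflection group trick, they obtained a 4-dimensional Poincar\'e duality group with no manifold model \cite{O3}, and a counterexample to the Borel conjecture in dimension four with hyperbolic fundamental group \cite{O4}. These are the results closest to ours. Their main theorems make no claim about the boundary at infinity, and the reflection trick will in general produce a boundary that is not a manifold (compare \cite{DJ}). From this work we use the following statement. It is the case $d=3$ of the proposition ``Parity chamber data'' in \cite[Section 3.2]{O4}.

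\begin{Thm}[OpenAI]\label{fail}
There is a compact oriented smooth 4-manifold $X$, with free fundamental group, which has the following properties. The module $\pi_2(X)$ has a hyperbolic basis of framed immersed spheres with vanishing self-intersections. If $P$ is obtained by attaching 3-cells to $X$ along these spheres, then $(P,\partial X)$ is a Poincar\'e pair and $P$ is homotopy equivalent to a graph. There is no compact topological 4-manifold $V$ with $\partial V=\partial X$ admitting a homotopy equivalence $V\to P$ whose restriction to the boundary is homotopic to the inclusion.
\end{Thm}

As the spheres are framed, the stable normal bundle of $X$ extends over $P$. So $X\to P$ is a degree one normal map, equal to the identity on the boundary, whose surgery obstruction vanishes. It is not normally bordant rel boundary to a homotopy equivalence.

\subsection{Example: actions which do not extend.} A link is a {\it generalized Borromean link} if it is obtained from the Borromean rings by finitely many moves, each of which replaces a component either by its untwisted Bing double or by two untwisted parallel copies. The components of such a link are unknotted. These links give universal surgery problems, in the following classical sense (see \cite{CF}, \cite{Fr}, \cite[Chapter 12]{FQ}, and \cite[Sections 1 and 7]{FK}).

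\begin{Thm}[Casson, Freedman]\label{universal}
Suppose that, for every untwisted Whitehead double of a generalized Borromean link, the result of zero surgery bounds a compact aspherical topological 4-manifold whose fundamental group is freely generated by meridians of the link. Then every 4-dimensional degree one normal map which is the identity on the boundary and has vanishing surgery obstruction is normally bordant rel boundary to a homotopy equivalence.
\end{Thm}

Freedman \cite{Fr} used this to reformulate surgery as the problem of extending certain actions of free groups from $S^3$ to the 4-ball (see also \cite{FS}). The limit sets of these actions are Cantor sets. What we add is that each such action can be recovered from the action of a hyperbolic group on its own boundary.

\section{Special Cantor sets in $S^3$.}

A {\it marked 3-manifold} is a closed connected oriented 3-manifold $Y$ together with an epimorphism $\phi:\pi_1(Y)\to F$, where $F$ is free of finite rank at least two. We write $\tilde Y$ for the cover with deck group $F$, and $\hat Y=\tilde Y\cup\Lambda$ for its end compactification. Thus $\Lambda$ is the Cantor set of ends of $F$. If $F'\leq F$ has finite index, then $\tilde Y/F'$ is marked by $F'$.

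\begin{definition}
A marked 3-manifold is {\em spherical} if $\hat Y$ is homeomorphic to $S^3$. A {\em filling} of it is a compact aspherical topological 4-manifold $V$ with $\partial V=Y$, together with an isomorphism $\pi_1(V)\cong F$ under which the inclusion of $Y$ induces $\phi$.
\end{definition}

This section is devoted to proving:

\begin{Thm}\label{cantor}
There is a spherical marked 3-manifold $Y$ which has no filling, and such that $\tilde Y/F'$ has a smooth filling for some subgroup $F'\leq F$ of index two.
\end{Thm}

Steps 1--3 below are due to Freedman \cite{Fr}, and use the shrinking method of Bing \cite{Bi}. The idea of Step 5 is due to Krushkal \cite{Kr}. We give the arguments in the form in which we need them.

\vskip 10pt

\noindent{\bf Step 1: The 3-manifolds.}

\vskip 5pt

Let $J$ be a generalized Borromean link with components $J_1,\ldots,J_n$. Replace each $J_i$ by two untwisted parallel copies $J_i^+$ and $J_i^-$. Call the resulting generalized Borromean link $J'$, and let $E$ be its exterior. For each $i$, glue the boundary torus of $E$ around $J_i^+$ to the one around $J_i^-$, by a map which acts on meridian and longitude as $(m,\ell)\mapsto\pm(\ell,m)$. The result is a closed oriented 3-manifold $Y$. The graph dual to the $n$ glued tori is a wedge of circles, and this provides a marking $\phi:\pi_1(Y)\to F$, with $F$ of rank $n$.

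Zero surgery along the Whitehead curve in a solid torus produces the product of a pair of pants with a circle, with two of its boundary tori glued in the above manner. Hence $Y$ is the result of zero surgery on an untwisted Whitehead double of $J$, and the signs in the gluing maps correspond to the signs of the clasps \cite{Fr}.

\vskip 10pt

\noindent{\bf Step 2: Embedding the cover in $S^3$.}

\vskip 5pt

The cover $\tilde Y$ consists of copies of $E$, arranged according to the Cayley tree of $F$. Place one copy in $S^3$ as the exterior of $J'$. An adjacent copy is attached, say, along its torus around $J_i^-$ to the boundary of the tubular neighborhood $\nu(J_i^+)$. As $J_i^-$ is unknotted, its exterior is a solid torus, whose meridian is the longitude of $J_i^-$. So the gluing map extends to a homeomorphism from the exterior of $J_i^-$ onto $\nu(J_i^+)$. This places the adjacent copy of $E$ inside $\nu(J_i^+)$, where its complement consists of $2n-1$ solid tori.

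Continuing in this way, we embed $\tilde Y$ in $S^3$ as the complement of $\bigcap_k\mathcal U_k$, where each $\mathcal U_k$ is a finite disjoint union of solid tori and $\mathcal U_{k+1}$ lies in the interior of $\mathcal U_k$. The components of $\bigcap_k\mathcal U_k$ correspond to the ends of $\tilde Y$. Collapsing each of them to a point yields $\hat Y$.

We refine this family of solid tori. The sequence of moves defining $J'$ cuts $E$ into {\it blocks}, which form a rooted tree. The root is the exterior of the Borromean rings. Each Bing doubling contributes another exterior of the Borromean rings. Each parallel doubling contributes the exterior of the link consisting of an unknot and two of its meridians. All the tori separating the blocks are unknotted in $S^3$. Adding the solid tori that they bound to our nested family, we find that every solid torus $U$ in the family contains exactly two {\it children}. Up to a homeomorphism of $U$, these are tubular neighborhoods of one of the following:
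\begin{enumerate}
\item[(a)] the Bing double of the core of $U$,
\item[(b)] two parallel copies of the core of $U$,
\item[(c)] the core of $U$, and a small meridian circle of that core.
\end{enumerate}
For Borromean blocks we always get (a), by the symmetry of the Borromean rings. For the other blocks we get (b) or (c), according to the torus through which the block is entered.

Call the passage from $U$ to a child {\it good} if we are in case (a), or if the child is the small meridian in case (c). A path through the tree of blocks of $E$, between two different boundary tori, has a block closest to the root. Either this block is Borromean, or the path enters and leaves it through the two parallel copies. In both cases the passage is good. Therefore at least one good passage occurs on the way from a component of $\mathcal U_k$ to any component of $\mathcal U_{k+1}$ inside it.

\vskip 10pt

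\noindent{\bf Step 3: Shrinking.}

\vskip 5pt

We show that $\hat Y\cong S^3$. By the Bing shrinking criterion \cite[Sections 5 and 9]{Dav}, it is enough to find, for each component $U_0$ of some $\mathcal U_k$ and each $\epsilon>0$, a homeomorphism supported in $U_0$ which takes every component of $U_0\cap\bigcap_j\mathcal U_j$ to a set of diameter less than $\epsilon$.

Take a slightly smaller concentric solid torus $U_0'$ containing the children of $U_0$, and use it in place of $U_0$. After squeezing $U_0'$ towards its core, we can cut it along meridian discs $\Delta_1,\ldots,\Delta_r$, with $r\geq 3$, into balls of diameter less than $\epsilon/2$. Say that a solid torus $U\subset U_0'$ is in {\it normal position} if it meets $\bigcup\Delta_j$ in finitely many discs of the form $\mD^2\times\{t\}$, for some product structure $U\cong\mD^2\times S^1$. These discs are cyclically ordered, and each is labelled by an index $j$. Let $c(U)$ be the number of times the label changes as we go once around $U$. Thus $c(U_0')=r$. If $c(U)=0$, then $U$ meets at most one $\Delta_j$, and so has diameter less than $\epsilon$.

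Suppose $U$ is in normal position and $c=c(U)>0$, so that $c\geq 2$. We move its children into normal position by a homeomorphism supported in the interior of $U$. Copies of the core are made to run once around $U$, so they have the same value of $c$. A small meridian is placed between two consecutive discs, and has $c=0$. In case (a), pick two of the gaps at which the label changes, so that each of the two arcs between them contains at most $\lceil (c-2)/2\rceil$ changes. Put the two clasps in these gaps, along with any twisting. Each child now runs along one arc and back, so it has at most $2\lceil (c-2)/2\rceil\leq c-1$ changes.

We repeat this inside the children. The value of $c$ never increases, and as long as it is positive it drops at every good passage. So all components of $\mathcal U_{k+r}$ inside $U_0$ end up with diameter less than $\epsilon$. Hence $Y$ is spherical.

\vskip 10pt

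\noindent{\bf Step 4: Choosing the link.}

\vskip 5pt

Since $\tilde Y$ is the complement of a Cantor set in $S^3$, Alexander duality gives $H_1(\tilde Y)=0$. So $\ker\phi$ is perfect. The Whitehead double of $J$ is a boundary link, hence there is an epimorphism from $\pi_1(Y)$ to a free group of rank $n$ which takes suitably based meridians to a basis. This epimorphism kills the perfect group $\ker\phi$. As free groups are Hopfian, it agrees with $\phi$ up to an isomorphism of the target.

It follows that a filling of $Y$ is a 4-manifold of the kind required in Theorem \ref{universal}. If all the manifolds $Y$ from Step 1 had fillings, Theorem \ref{universal} would contradict Theorem \ref{fail}. We fix a link $J$ and signs for which $Y$ has no filling.

\vskip 10pt

\noindent{\bf Step 5: Filling a double cover.}

\vskip 5pt

Let $F'\leq F$ consist of the words of even length. Then $\tilde Y/F'$ is made of two copies $E_0,E_1$ of $E$, with the torus around $J_i^\pm$ in $E_0$ glued to the torus around $J_i^\mp$ in $E_1$. Write $J'=A\cup B$, where $A$ consists of the descendants of the first of the three Borromean rings. Each pair $J_i^\pm$ lies entirely in $A$ or entirely in $B$. Both $A$ and $B$ are unlinks, because our two moves take unlinks to unlinks. Each component of $B$ is null-homotopic in the complement of $A$, because the second and third rings are null-homotopic in the exterior of the first.

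Let $V_0$ be the exterior in the 4-ball of the standard discs bounded by $A$, and let $V_1$ be the exterior of those bounded by $B$. Then $\partial V_0$ is the union of $E_0$ with $2n$ solid tori. The meridians of these solid tori are the longitudes of the components of $A$ and the meridians of the components of $B$. The same holds for $V_1$ and $E_1$, with $A$ and $B$ exchanged. So the gluing maps between $E_0$ and $E_1$ extend over the solid tori. Gluing $V_0$ to $V_1$ along these solid tori, we get a smooth 4-manifold $V$ with boundary $\tilde Y/F'$.

Each $V_i$ is homotopy equivalent to a wedge of circles, given by the meridians of the deleted discs. Hence $V$ is homotopy equivalent to a finite 2-complex. In $V$, each meridian of $B$ in $V_1$ is identified with a component of $B$ in $\partial V_0$, which is null-homotopic. So $\pi_1(V_1)$ dies in $V$. Each meridian of $A$ in $V_0$ is identified with a curve in $V_1$, so $\pi_1(V_0)$ dies as well. By van Kampen's theorem, $\pi_1(V)$ is the fundamental group $F'$ of the dual graph, which has two vertices and $2n$ edges, and this identification is compatible with the marking.

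A finite 2-complex with free fundamental group is homotopy equivalent to a wedge of circles and 2-spheres \cite[Proposition 3.3]{Wa}. Since $\chi(V)=\chi(V_0)+\chi(V_1)=2-2n$ is the Euler characteristic of the dual graph, there are no 2-spheres. So $V$ is a filling, and Theorem \ref{cantor} is proved.

\section{Constructing the group.}

The Main Theorem follows by applying the next result to the manifold provided by Theorem \ref{cantor}.

\begin{Thm}\label{group}
Let $Y$ be a spherical marked 3-manifold, with free group $F$. There is a torsion-free hyperbolic group $G=W_0\rtimes F$ which acts freely and cocompactly on a CAT(0) cube complex, and has $\partial^\infty G\cong S^3$. For $F'\leq F$ of finite index, the subgroup $W_0\rtimes F'$ has a manifold model if and only if $\tilde Y/F'$ has a filling. A smooth filling gives a smooth model.
\end{Thm}

By \cite[Proposition 2.13]{PS}, the manifold $Y$ has a flag triangulation with no squares, that is, with no induced 4-cycles. Both conditions pass to the lifted triangulation $L$ of $\tilde Y$. Let $S$ be the vertex set of $L$, and let $W$ be the right-angled Coxeter group with a generator for each $s\in S$, where adjacent generators commute. The group $F$ acts on $L$, and hence on $W$. Define a homomorphism
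$$W\rtimes F\longrightarrow(\mZ_2)^{S/F}$$
by sending $F$ to zero, and each $s$ to the basis element indexed by its orbit. Let $G=W_0\rtimes F$ be the kernel. It has finite index. An element of finite order in $W\rtimes F$ lies in $W$, so it is conjugate into the subgroup generated by the vertices of a simplex. These vertices lie in distinct $F$-orbits. Therefore $G$ is torsion-free.

Suppose that $V$ is a filling of $\tilde Y/F'$. Its universal cover $\tilde V$ is contractible, and has boundary $\tilde Y$. Reflecting $\tilde V$ across the 3-cells dual to the vertices of $L$ produces a contractible 4-manifold, on which $W\rtimes F'$ acts properly and cocompactly. This is the reflection group trick \cite[Section 11.1]{Da}, and it can be carried out smoothly when $V$ is smooth. We obtain:

\vskip 10pt

\noindent{\bf Fact 1:} If $\tilde Y/F'$ has a (smooth) filling, then $W_0\rtimes F'$ has a (smooth) manifold model.

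\vskip 10pt

We will use two cube complexes. The first is the Davis complex $\Sigma$ of $W$. It has vertex set $W$, an edge labelled $s$ joining $w$ to $ws$, and a unit cube for each coset of the subgroup generated by a simplex of $L$. It is a complete 4-dimensional CAT(0) cube complex. The labels identify the link of each vertex with $L$, so $\Sigma$ is not locally finite. The group $W\rtimes F$ acts on it, and $F$ is the stabilizer of the base vertex $o=1$. A full subcomplex $K\subset L$ gives a convex subcomplex $\Sigma_K\subset\Sigma$ containing $o$, namely the Davis complex of the subgroup $W_K$ generated by its vertices.

The second complex is locally finite. Cubulations of reflected groups with free chamber group, and the use of grids to prove their hyperbolicity, also appear in \cite{O3,O4}. Let $T$ be the Cayley tree of $F$, and choose an equivariant map $p$ from $S$ to the vertices of $T$. This map is a quasi-isometry, and it identifies $\Lambda$ with $\partial^\infty T$. Choose an integer $R$ with $d(p(s),p(t))\leq R$ whenever $s$ and $t$ are adjacent, and let $T_s$ be the closed ball of radius $R$ about $p(s)$. For a simplex $\sigma$ of $L$, the subtree $T_\sigma=\bigcap_{s\in\sigma}T_s$ is nonempty. Set $T_\emptyset=T$. Now let
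$$D=\bigcup_Q\; Q\times T_{\sigma(Q)}\ \subset\ \Sigma\times T,$$
where $Q$ runs over the cubes of $\Sigma$ and $\sigma(Q)$ is the set of labels of $Q$. Let $q:D\to\Sigma$ be the projection.

The group $W\rtimes F$ acts diagonally on $D$, through its quotient $F$ on the second factor, and the action is simply transitive on vertices. Each vertex of $T$ lies in only finitely many $T_s$, so $D$ is locally finite. As all the $T_\sigma$ are contractible, $q$ is a homotopy equivalence, and $D$ is simply connected. The link of a vertex $(w,y)$ has a vertex for each $s$ with $y\in T_s$, and one for each edge $e$ of $T$ at $y$. Its simplices are the sets $\sigma$ with $y\in T_\sigma$, and the sets $\sigma\cup\{e\}$ with $e\subset T_\sigma$. This is a flag complex. So we have:

\vskip 10pt

\noindent{\bf Fact 2:} $D$ is a locally finite CAT(0) cube complex, on which $G$ acts freely and cocompactly.

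\vskip 10pt

The complex $D$ has two kinds of hyperplanes. Those {\it of type $\Sigma$} are the preimages $q^{-1}(h)$ of the hyperplanes $h$ of $\Sigma$; such a preimage is connected because the fibers of $q$ are. Two of them cross exactly when their images do. Those {\it of type $T$} are dual to edges $\{w\}\times e$, and each of them lies over the midpoint of a single edge $e$ of $T$. Two hyperplanes of type $T$ never cross. Moreover:
\begin{itemize}
\item[($*$)] if a hyperplane of type $T$ lying over $e$ crosses a hyperplane of type $\Sigma$ labelled $s$, then $e\subset T_s$.
\end{itemize}
An edge path is a combinatorial geodesic exactly when it crosses no hyperplane twice. So $q$ takes combinatorial geodesics to combinatorial geodesics, once pauses are deleted, and the trees $\{w\}\times T$ are convex.

\vskip 10pt

\noindent{\bf Fact 3:} Both $\Sigma$ and $D$ are Gromov hyperbolic. In particular $G$ is hyperbolic, and $F$ is quasiconvex in $G$.

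\vskip 10pt

A {\it grid} consists of two chains of disjoint hyperplanes, in which each hyperplane separates its two neighbors, such that every member of one chain crosses every member of the other. A finite dimensional CAT(0) cube complex is hyperbolic if and only if the shorter chain in a grid has uniformly bounded length \cite[Section 3]{Ge}.

Suppose that two disjoint hyperplanes of $\Sigma$ both crossed two other disjoint hyperplanes. The four reflections would generate $D_\infty\times D_\infty$, and would lie in $W_K$ for some finite full subcomplex $K$. But $W_K$ is hyperbolic by Moussong's theorem \cite[Corollary 12.6.3]{Da}, since $K$ has no squares. So this does not happen, and $\Sigma$ is hyperbolic.

Now take a grid in $D$ with both chains of length at least two. One of the chains has only hyperplanes of type $\Sigma$. Let $b,b'$ be two of its members, and let $s$ be the label of $b$. Let $\gamma$ be a shortest edge path between the carriers of the first and last members of the other chain. Every hyperplane crossed by $\gamma$ separates these two members, so it crosses both $b$ and $b'$. By the previous paragraph, the hyperplanes of type $\Sigma$ crossed by $\gamma$ cross each other, so there are at most four of them. The rest of $\gamma$ consists of at most five geodesic segments in trees $\{w\}\times T$. By ($*$) each segment lies over $T_s$, and has length at most $2R$. Hence the other chain has at most $10R+6$ members. This proves {\bf Fact 3}.

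\vskip 10pt

Let $\Lambda_F\subset\partial^\infty G$ be the limit set of $F$, and put $\Omega=\partial^\infty G-\Lambda_F$. By construction, the Cantor set $\Lambda\subset\hat Y$ is visible in the compactified link of $o$. The heart of the matter is that it is also visible at infinity.

\vskip 10pt

\noindent{\bf Assertion:} The boundary $\partial^\infty G$ is homeomorphic to $S^3$, and $\Omega$ is $F$-equivariantly homeomorphic to $\tilde Y$.

\vskip 10pt

We first finish the proof of Theorem \ref{group} assuming the {\bf Assertion}. Suppose that $M$ is a manifold model for $W_0\rtimes F'$, and write $Y'=\tilde Y/F'$. We must produce a filling of $Y'$. Since the boundary of the group is $S^3$, the dimension of $M$ is four \cite{BM}.

Attaching $\partial^\infty G$ to $\tilde M$ gives a compact finite dimensional absolute retract, in which $\partial^\infty G$ is a $Z$-set, and to which the group action extends. This is proved in \cite{BM} for the Rips complex, and it transfers to $\tilde M$ by \cite{GM}. As $F'$ is torsion-free and quasiconvex, with limit set $\Lambda_F$, it acts freely, properly discontinuously and cocompactly on $\tilde M\cup\Omega$ (see \cite{Sw}). So
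$$X=(\tilde M\cup\Omega)/F'$$
is a compact finite dimensional ANR. By the {\bf Assertion} it contains $\Omega/F'=Y'$, which is a $Z$-set whose complement is a 4-manifold. The space $\tilde M\cup\Omega$ is contractible. Hence $X$ is aspherical with fundamental group $F'$, and the inclusion of $Y'$ induces the marking.

Form the ANR $X^+=X\cup\big(Y'\times[0,\infty)\big)$, by gluing along $Y'=Y'\times\{0\}$. At a point $x\in Y'$, both pieces have trivial local homology, since $Y'$ is a $Z$-set in each. The Mayer--Vietoris sequence gives $H_k(X^+,X^+-x)\cong H_{k-1}(Y',Y'-x)$. Therefore:

\vskip 10pt

\noindent{\bf Fact 4:} $X^+$ is a connected ANR homology 4-manifold, and $X^+-Y'$ is a manifold.

\vskip 10pt

We now invoke two theorems of Quinn. First, a connected finite dimensional ANR homology manifold of dimension at least four which has a manifold point is the image of a manifold under a proper cell-like map (\cite{Q2}, and \cite[Section 2.6]{Q1} for dimension four). Let $g:N\to X^+$ be such a map. Secondly, a proper cell-like map between 4-manifolds can be approximated by homeomorphisms, with arbitrarily fine control \cite[Section 2.6]{Q1}. Apply this over $Y'\times(0,\infty)$, with control tending to zero towards $X$. We may thus assume that $g$ is a homeomorphism over $Y'\times(0,\infty)$.

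Then $V=g^{-1}\big(X\cup (Y'\times[0,1])\big)$ is a compact 4-manifold with boundary $Y'$. The restriction of $g$ to $V$ is a cell-like map of compact ANRs, hence a homotopy equivalence. So $V$ is a filling of $Y'$, as required.

\vskip 20pt

It remains to prove the {\bf Assertion}. As in \cite{DJL}, we compare the boundary at infinity with a vertex link by means of geodesic retraction. The new difficulty is that $\Sigma$ is not proper, so that its spheres are not compact, and its visual boundary is only a part of $\partial^\infty G$. We deal with this by allowing a geodesic to leave a vertex in an {\it ideal direction} $\lambda\in\Lambda$.

Let $C\subset\Sigma$ be a finite convex subcomplex containing $o$, and let $H(C)$ be the set of points at distance exactly $1/4$ from $C$. The distance to $C$ is convex along a geodesic issuing from $o$, so it is strictly increasing once it is positive. Hence such a geodesic meets $H(C)$ at most once, and the intersection point depends continuously on the geodesic. The set $H(C)$ lies in the cubes $Q$ which meet $C$. On such a cube, the distance to $C$ is the distance to the face $Q\cap C$.

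For $j=0,1,2$, let $K_j$ be the full subcomplex of $L$ spanned by the vertices at combinatorial distance at most $j$ from the set of labels of edges of $C$. Put $K=K_2$. This is a finite complex, and $C\subset\Sigma_{K_0}$. Consider a direction $u\in|L|-|K|$ at a vertex $v$ of $C$. The simplex supporting $u$ has no vertex in $K_1$. So a path from $|K_0|$ to $u$ must cross the subcomplex spanned by the vertices of $K_1$ not in $K_0$. Disjoint subcomplexes of an all-right spherical complex are at distance at least $\pi/2$, and we conclude:
\begin{itemize}
\item[($**$)] a direction $u\in|L|-|K|$ at $v$ makes an angle of at least $\pi$ with every direction in $C$. In particular, it continues the geodesic $[o,v]$.
\end{itemize}
Write $(v,u)$ for the point at distance $1/4$ from $v$ in the direction $u$. A cube which meets $C$ in more than a vertex has all its labels in $K_1$. So $H(C)$ is the union of the compact set $H(C)\cap\Sigma_K$ with one copy $\{v\}\times(|L|-|K|)$ for each vertex $v$ of $C$. Compactify each of these copies by adding $\{v\}\times\Lambda$, and call the resulting compact space $\hat H(C)$. For instance, $\hat H(\{o\})=\hat Y$.

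For $C\subset C'$, geodesic retraction towards $o$ gives a map $H(C')\to H(C)$. We extend it to $\hat H(C')\to\hat H(C)$ as follows. An ideal point $(v,\lambda)$ is sent to itself if $v\in C$, and otherwise to the point where $[o,v]$ meets $H(C)$. Recall that a {\it near-homeomorphism} is a uniform limit of homeomorphisms.

\vskip 10pt

\noindent{\bf Fact 5:} Each $\hat H(C)$ is homeomorphic to $S^3$, and each map $\hat H(C')\to\hat H(C)$ is a near-homeomorphism.

\vskip 10pt

To prove this, we replace $L$ by a finite complex. Let $K_0\subset K_1\subset K$ be the subcomplexes associated to $C'$. Choose a compact PL 3-manifold in $\tilde Y$ whose interior contains $|K|$, and triangulate it so that $K$ is a subcomplex. Here we use that $Y$ is spherical: the closure of the complement of this submanifold in $\hat Y\cong S^3$ is a compact 3-manifold, so the triangulation extends over it \cite{Mo}. Subdivide barycentrically relative to $K$. Since $K$ is flag, the result is a finite flag triangulation $L^+$ of $\hat Y$, containing $K$ as a full subcomplex. The set $|K|$ is a neighborhood of each vertex of $K_1$, so these vertices have the same stars in $L$ and in $L^+$.

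Let $\Sigma^+$ be the Davis complex of $L^+$. It is a CAT(0) PL 4-manifold, which contains $\Sigma_K$ as a convex subcomplex. Define $H^+(C)$ and $H^+(C')$ inside $\Sigma^+$ as before. Property ($**$) and the description following it hold in $\Sigma^+$ as well, with $|L^+|-|K|=\hat Y-|K|$ in place of $|L|-|K|$. This gives homeomorphisms
$$\hat H(C)\cong H^+(C),\qquad \hat H(C')\cong H^+(C'),$$
which are the identity on $\Sigma_K$ and on each $\{v\}\times(\hat Y-|K|)$. They commute with the retractions. On $\Sigma_K$ this holds by convexity. For a point $(v,u)$ with $u\notin|K|$ it holds by ($**$): in both settings, the point is fixed if $v\in C$, and otherwise goes to $[o,v]\cap H(C)$. So it suffices to prove {\bf Fact 5} for $H^+$.

In each cube $Q$ meeting $C$, rescaling the coordinates normal to $Q\cap C$ identifies $H^+(C)$ with the boundary of a cubical regular neighborhood of $C$ in $\Sigma^+$. Hence $H^+(C)$ is a closed 3-manifold. By \cite[Section 3]{DJ}, the boundary $\partial^\infty\Sigma^+$ is a 3-sphere, and its geodesic retractions onto the metric spheres about $o$ are cell-like. In other words, for each $x\neq o$ the set of rays from $o$ passing through $x$ is cell-like. So the map $\partial^\infty\Sigma^+\to H^+(C)$, which sends a ray to the point where it crosses $H^+(C)$, is cell-like. A cell-like map from $S^3$ onto a 3-manifold is a near-homeomorphism \cite{Ar,Si}. Thus $H^+(C)\cong S^3$, and the same holds for $C'$. Finally, if homeomorphisms $f,f'$ approximate the maps from $\partial^\infty\Sigma^+$ to $H^+(C)$ and $H^+(C')$, then $f\circ(f')^{-1}$ approximates the retraction $H^+(C')\to H^+(C)$. This proves {\bf Fact 5}.

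\vskip 10pt

The convex hull of finitely many vertices of $\Sigma$ is a finite complex. So we can exhaust $\Sigma$ by finite convex subcomplexes $\{o\}=C_0\subset C_1\subset\cdots$. Let
$$Z=\varprojlim\hat H(C_n).$$
By {\bf Fact 5} and Brown's theorem on inverse limits of near-homeomorphisms \cite{Br}, the space $Z$ is homeomorphic to $S^3$, and the projection $\rho:Z\to\hat H(C_0)=\hat Y$ is a near-homeomorphism.

The points of $Z$ are easy to list. A point with some ideal coordinate $(v,\lambda)$ has all its later coordinates equal to $(v,\lambda)$, and we denote it by this pair. Every pair with $v\in W$ and $\lambda\in\Lambda$ occurs. Any other point has coordinates $x_n\in H(C_n)$, and the segments $[o,x_n]$ are nested. Their lengths are unbounded, for otherwise the $x_n$ would converge to a point of some $C_m$, contradicting $d(x_n,C_n)=1/4$. So the remaining points of $Z$ are exactly the geodesic rays in $\Sigma$ issuing from $o$.

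We now identify $Z$ with $\partial^\infty G=\partial^\infty D$. Let $\gamma$ be a combinatorial geodesic ray in $D$. If $\gamma$ crosses infinitely many hyperplanes of type $\Sigma$, then $q(\gamma)$ is a combinatorial geodesic ray in the hyperbolic space $\Sigma$. In this case, let $\Phi(\gamma)\in Z$ be the CAT(0) ray from $o$ with the same endpoint. Otherwise $\gamma$ eventually stays in one tree $\{v\}\times T$ and converges to an end $\lambda$ of $T$, and we put $\Phi(\gamma)=(v,\lambda)$. We also define $\Phi$ on the vertices of $D$. For each vertex $y$ of $T$, choose an end $\lambda(y)$ such that the ray from $1$ to $\lambda(y)$ passes through $y$, and put $\Phi(w,y)=(w,\lambda(y))$.

\vskip 10pt

\noindent{\bf Fact 6:} If vertices $z_i=(w_i,y_i)$ of $D$ converge to the endpoint of $\gamma$, then $\Phi(z_i)$ converges to $\Phi(\gamma)$ in $Z$.

\vskip 10pt

We fix $n$ and check convergence of the $n$th coordinates. Suppose first that $\Phi(\gamma)$ is a ray. There is a constant $\delta$ such that, for each $t$ and all large $i$, a combinatorial geodesic from $\gamma(0)$ to $z_i$ passes within $\delta$ of $\gamma(t)$. The map $q$ preserves combinatorial geodesics and does not increase distances. So the $w_i$ converge to the endpoint of $q(\gamma)$ in the Gromov boundary of $\Sigma$. Since $\Sigma$ is hyperbolic and CAT(0), the segments $[o,w_i]$ converge to $\Phi(\gamma)$ uniformly on bounded intervals. Hence the points where they cross $H(C_n)$ converge to the point where $\Phi(\gamma)$ does.

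Now suppose that $\Phi(\gamma)=(v,\lambda)$. Let $(v,y_i')$ be the vertex of the convex subcomplex $\{v\}\times T$ nearest to $z_i$ in the combinatorial metric. Every vertex $(v,y)$ is joined to $z_i$ by a combinatorial geodesic through $(v,y_i')$. So the Gromov product of $z_i$ and $(v,y)$, based at $(v,1)$, equals that of $y_i'$ and $y$ in $T$. It follows that $y_i'\to\lambda$. For the indices with $w_i=v$ we have $y_i=y_i'$, and the claim is clear.

For the other indices, let $u_i\in|L|$ be the initial direction of the CAT(0) segment $[v,w_i]$, and let $s$ be a vertex of the simplex supporting $u_i$. This segment stays in the combinatorial convex hull of its endpoints, so the hyperplane $h$ dual to the edge from $v$ to $vs$ separates $v$ from $w_i$. We claim that $y_i'\in T_s$. If not, let $e$ be the first edge of the path in $T$ from $T_s$ to $y_i'$, and let $y\in T_s$ be its initial vertex. The four vertices
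$$(v,y),\qquad(vs,y),\qquad(v,y_i'),\qquad z_i$$
lie in the four different sectors determined by $q^{-1}(h)$ and the hyperplane dual to $\{v\}\times e$. So these two hyperplanes cross, which contradicts ($*$).

Thus $d(p(s),y_i')\leq R$, and therefore $u_i\to\lambda$ in $\hat Y$. Apply ($**$) to some $C_m$ containing both $v$ and $C_n$. For large $i$, the segment $[o,w_i]$ passes through $v$, and leaves $C_m$ there in the direction $u_i$. If $v\notin C_n$, the $n$th coordinate of $\Phi(z_i)$ is then the point where $[o,v]$ meets $H(C_n)$, which is the $n$th coordinate of $(v,\lambda)$. If $v\in C_n$, it is $(v,u_i)$, which converges to $(v,\lambda)$. This proves {\bf Fact 6}.

\vskip 10pt

By {\bf Fact 6}, the point $\Phi(\gamma)$ depends only on the endpoint of $\gamma$, so we have a map $\Phi:\partial^\infty D\to Z$. It is continuous. Indeed, if $\xi_j\to\xi$, we can choose vertices $z_j$ so close to $\xi_j$ that $z_j\to\xi$ and the distance from $\Phi(z_j)$ to $\Phi(\xi_j)$ tends to zero.

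The map $\Phi$ is onto. A pair $(v,\lambda)$ is the image of a ray in $\{v\}\times T$. Given a ray in $\Sigma$, choose vertices $w_i$ going to infinity at bounded distance from it. Then $\Phi(w_i,1)$ converges to this ray, and a subsequence of the vertices $(w_i,1)$ converges to a point of $\partial^\infty D$.

The map $\Phi$ is also injective. Two rays with the same image $(v,\lambda)$ eventually coincide. Suppose that two distinct points of $\partial^\infty D$ had the same ray as their image, and join them by a bi-infinite combinatorial geodesic in $D$. Its projection would be a bi-infinite combinatorial geodesic in $\Sigma$ whose two ends converge to the same boundary point, which is impossible. So $\Phi$ is a homeomorphism, and $\partial^\infty G\cong S^3$.

Finally, consider the near-homeomorphism $\rho\circ\Phi:\partial^\infty G\to\hat Y$. It records the initial direction at $o$, so it is $F$-equivariant. The only points of $Z$ which $\rho$ sends into $\Lambda$ are the pairs $(o,\lambda)$, and these correspond to the limit set $\Lambda_F$ of $\{o\}\times T$. So we get a proper equivariant map $\Omega\to\tilde Y$. Its point inverses are cellular, since they are point inverses of a near-homeomorphism of $S^3$. It descends to a cellular map $\Omega/F\to Y$ of closed 3-manifolds. By Armentrout's theorem \cite{Ar}, this map can be approximated by, and hence is homotopic to, a homeomorphism. Lifting the homotopy gives an $F$-equivariant homeomorphism $\Omega\cong\tilde Y$. This establishes the {\bf Assertion}, and with it Theorem \ref{group} and the Main Theorem.

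\section{Concluding remarks.}

The knot obstruction of \cite{DJL} is inherited by subgroups of finite index. Property (4) shows that ours is not. In particular, among torsion-free hyperbolic groups with boundary $S^3$, having a manifold model is not a commensurability invariant. The virtual form of Gromov's question is left open.

\vskip 10pt

\noindent{\bf Question:} Does every hyperbolic group with boundary $S^3$ have a subgroup of finite index which has a manifold model?

\vskip 10pt

\noindent By Theorem \ref{group}, a counterexample would follow from a spherical marked 3-manifold such that none of the finite covers $\tilde Y/F'$ has a filling. Step 5 shows that the manifolds of Section 3 are not of this kind.

The smooth part of Theorem \ref{group} goes in one direction only. Our filling is obtained from a resolution of a homology manifold, and there is no reason for it to be smoothable, even when $M$ is smooth. This suggests a 4-dimensional version of the examples in Section 2.1.

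\vskip 10pt

\noindent{\bf Question:} Is there a hyperbolic group with boundary $S^3$ which has a topological manifold model, but no smooth one?

\vskip 10pt

Lastly, our result concerns the existence of models, while the examples in \cite{O4} concern their uniqueness. It would be interesting to have both phenomena with a sphere at infinity.

\vskip 10pt

\noindent{\bf Question:} Can a hyperbolic group with boundary $S^3$ have two manifold models which are not homeomorphic?

\end{document}
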